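\documentclass[12pt]{article}
\usepackage{amsmath, amssymb}

\newcommand{\M}{\overline{\mathcal M}}
\newcommand{\Mo}{\mathcal M}
\newcommand{\Q}{\mathbb Q}
\newcommand{\vw}{\mathcal W}
\newcommand{\eps}{\varepsilon}
\newcommand{\gw}[2]{\langle\!\langle\, #2 \,\rangle\!\rangle_{#1}}
\newcommand{\pf}{\noindent{\bf Proof.} }

\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{pro}[lem]{Proposition}
\newtheorem{rem}[lem]{Remark}

\title{Topological Recursion Relations Below Degree $g$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give explicit topological recursion relations in every genus $g$ which begin
in degree at most $\lfloor 2g/3\rfloor+1$. They move descendants to one chosen
marked point. It follows that tautological classes of degree greater than $2g/3$
vanish on mapping class groups of surfaces with boundary, and we construct nonzero
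ones of degree $3\lfloor g/5\rfloor$. We also show that the representation of $S_n$
indexed by $\mu$ can occur in $R^*(\Mo_{g,n})$ only if
$2\mu_2+3\mu_3+5\mu_4+6\mu_5+\cdots\le g$. This condition is sufficient when $\mu$
has at most three rows. It is sufficient for every $\mu$ in the ring defined by
Pixton's relations.
\end{abstract}

Throughout this paper $g\ge 2$. Every relation in the tautological ring
$R^*(\M_{g,n})$ of the moduli space of stable curves gives a universal equation for
Gromov-Witten invariants. The topological recursion relations are those which remove
$\psi$ classes, and hence descendants. Getzler \cite{Ge} studied them in genus 2, and
Kimura and Liu \cite{KL} found the one for $\psi_1^3$ in genus 3. In any genus, a
monomial of degree at least $g$ in the $\psi$ and $\kappa$ classes is a tautological
boundary class, by the work of Looijenga \cite{Lo}, Ionel \cite{Io}, Graber-Vakil
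\cite{GV} and Faber-Pandharipande \cite{FP}. The resulting relations of degree $g$
are studied explicitly in \cite{CJWZ} and \cite{JW}.

Since $\psi_1^{g-1}\neq0$ on $\Mo_{g,1}$, the degree $g$ in this statement cannot be
lowered. Our main result is that $g$ can be replaced by $2g/3$ if descendants are
allowed to move to one distinguished point. We label the marked points of $\M_{g,n+1}$
by $0,1,\ldots,n$, and write $\partial R^*$ for the ideal of tautological boundary
classes. Chow rings and cohomology have rational coefficients, and degree means complex
codimension.

\begin{thm}\label{thm:TRR}
Let $P$ be one of the following classes on $\M_{g,n+1}$.
\begin{enumerate}
\item[(i)] A monomial $\psi_1^{a_1}\cdots\psi_n^{a_n}$ with
$\lceil 3a_1/2\rceil+\cdots+\lceil 3a_n/2\rceil>g$.
\item[(ii)] Any homogeneous polynomial of degree $d>2g/3$ in the $\psi$ and $\kappa$
classes.
\end{enumerate}
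Then there is a polynomial $P'$ in the $\psi$ and $\kappa$ classes such that
\[ P-\psi_0\,P'\in\partial R^*(\M_{g,n+1}). \]
\end{thm}
The relation in case (i), including its boundary terms, is equation \eqref{eqn:TRR}.

Antisymmetrizing these relations removes the term $\psi_0P'$. Let
$\mu=(\mu_1\ge\mu_2\ge\cdots)$ be a partition of $n$, and fill its Young diagram with
$1,\ldots,n$. Let $V_\mu$ be the product of the differences $\psi_j-\psi_i$ over all
pairs $i<j$ in the same column. This is the Specht polynomial, whose translates span
the irreducible representation $S^\mu$ of $S_n$. Define
\[ g(\mu):=\sum_{i\ge1}\Big\lceil \frac{3(i-1)}{2}\Big\rceil\,\mu_i
 =2\mu_2+3\mu_3+5\mu_4+6\mu_5+8\mu_6+\cdots. \]

\begin{thm}\label{thm:rep}
Let $\mu$ be a partition of $n$.
\begin{enumerate}
\item[(i)] If $g<g(\mu)$, then $V_\mu\in\partial R^*(\M_{g,n})$, and $S^\mu$ does not
occur in $R^*(\Mo_{g,n})$ in any degree.
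\item[(ii)] If $g\ge g(\mu)$, then $V_\mu$ is not in the ideal of Pixton's relations on
$\Mo_{g,n}$. Hence $S^\mu$ occurs in the quotient of $\Q[\kappa,\psi]$ by that ideal.
\item[(iii)] If $g\ge g(\mu)$ and $\mu$ has at most three rows, then $V_\mu\ne0$ in
$H^*(\Mo_{g,n})$. Hence $S^\mu$ occurs in $R^*(\Mo_{g,n})$.
\end{enumerate}
\end{thm}

There is also a topological form of these results. Let $\Gamma^1_{g,n}$ be the mapping
class group of a genus-$g$ surface with one boundary circle and $n$ marked points, all
fixed pointwise. Let $\tau(g)$ be the largest $d$ such that, for some $n$, a polynomial
in the classes $\kappa_b$ and $\psi_1,\ldots,\psi_n$ is nonzero in
$H^{2d}(\Gamma^1_{g,n})$. The vanishing theorems quoted above give $\tau(g)\le g-1$.

\begin{thm}\label{thm:mcg}
We have
\[ 3\lfloor g/5\rfloor\le\tau(g)\le 2g/3. \]
Moreover, a monomial in the $\psi$ classes with $m_1$ exponents equal to $1$,
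$m_2\le m_1$ exponents equal to $2$, and no higher exponents, vanishes in
$H^*(\Gamma^1_{g,n})$ if and only if $2m_1+3m_2>g$.
\end{thm}
In particular, all Miller-Morita-Mumford numbers vanish for a bundle of genus-$g$
surfaces with one trivialized boundary circle over a closed oriented manifold of
dimension greater than $4g/3$.

The proof of Theorem~\ref{thm:TRR} starts from the 3-spin relations of
Pandharipande-Pixton-Zvonkine \cite{PPZ}, in which each marked point carries one of two
hypergeometric series. Multiplying such a relation by $\psi_i^a$ uses up $3a$ in the
inequality which makes the relation valid. The main observation is that a Pad\'e
approximant for the two series produces the same leading term $\psi_i^a$ and uses up only
$\lfloor 3a/2\rfloor$. The distinguished point absorbs a parity condition. For the
nonvanishing statements we detect one class in genus 2 and one in genus 5, and then take
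products.

In Section~\ref{sec:app} we give three applications. For fixed $g$, the dimension of
$R^*(\Mo_{g,n})$ has order exactly $n^{\lfloor g/2\rfloor}$. The dimension of
$R^*(\Mo_g)$ is at most $\exp((2\pi/3+o(1))\sqrt g)$, and the Faber-Zagier relations
cannot give a smaller constant. Finally, the analogue for $\Mo_{g,n}$ of Faber's pairing
conjecture, formulated by Buryak-Shadrin-Zvonkine \cite{BSZ}, fails on $\Mo_{10,6}$.
Faber's original conjecture \cite{Fa} was recently disproved in genus 25 by Pixton
\cite{P2}.

We do not prove Theorem~\ref{thm:rep}(iii) for general $\mu$, and we do not determine
$\tau(g)$ exactly. Pixton's relations are now known to be incomplete on $\M_{g,n}$
(cf.\ \cite{CKPPPS}, \cite{OA}). To our knowledge their completeness on $\Mo_{g,n}$ is
open, so Theorem~\ref{thm:rep}(ii) does not settle these questions.

\section{Preliminaries}\label{sec:pre}

The ring $R^*(\M_{g,n})$ is spanned by the classes $\xi_{\Gamma*}(\alpha)$, where
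$\Gamma$ is a stable graph, $\xi_\Gamma$ is its gluing map, and $\alpha$ is a monomial in
$\psi$ and $\kappa$ classes. The graphs with at least one edge span the ideal
$\partial R^*(\M_{g,n})$. The ring $R^*(\Mo_{g,n})$ is the image of the polynomial ring
$\Q[\kappa,\psi]=\Q[\kappa_1,\kappa_2,\ldots,\psi_1,\ldots,\psi_n]$ in the Chow ring of
$\Mo_{g,n}$. We write $[X]_m$ for the degree-$m$ part of $X$.

Let $\pi$ be the map which forgets an additional marked point $\bullet$. We use the
Arbarello-Cornalba $\kappa$ classes, so that
\begin{equation}\label{eqn:forget}
\kappa_b=\pi_*(\psi_\bullet^{b+1}),\qquad
\pi^*\kappa_b=\kappa_b-\psi_\bullet^b,\qquad
\psi_\bullet\,\pi^*\psi_i=\psi_\bullet\,\psi_i .
\end{equation}
We also have
\begin{equation}\label{eqn:push}
\pi_*(\psi_\bullet\cdot\partial R^*)\subset\partial R^* .
\end{equation}
Indeed, if $\bullet$ lies on a trivalent vertex of genus 0, then $\psi_\bullet$ vanishes
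on the stratum. Otherwise the graph stays stable when $\bullet$ is removed, and it keeps
all of its edges.

We now recall the 3-spin relations. Let
\begin{align*}
B_0(z)&=\sum_{m\ge0}\frac{(6m)!}{(2m)!\,(3m)!}(-z)^m=1-60z+27720z^2-\cdots,\\
B_1(z)&=\sum_{m\ge0}\frac{1+6m}{1-6m}\,\frac{(6m)!}{(2m)!\,(3m)!}(-z)^m
 =1+84z-32760z^2+\cdots.
\end{align*}
For a power series we put $\{\sum c_bz^b\}_\kappa=\sum c_b\kappa_b$, and we define
$K=\exp(-\{\log B_0(z)\}_\kappa)$. Let $\eps$ assign a number $\eps_i\in\{0,1\}$ to each
marked point. For each vertex $v$ of a stable graph, take a variable $\zeta_v$ with
$\zeta_v^2=1$. The class ${\mathcal R}^m_{g,\eps}$ is the degree-$m$ part of
\[
\sum_\Gamma\frac{1}{|{\rm Aut}\,\Gamma|\;2^{h^1(\Gamma)}}\;\xi_{\Gamma*}
\Big[\prod_v e^{-\{\log B_0(\zeta_vz)\}_{\kappa}}
\prod_i\zeta_{v(i)}^{\eps_i}B_{\eps_i}(\zeta_{v(i)}\psi_i)
\prod_e\Delta_e\Big]_{\prod_v\zeta_v^{g(v)-1}} .
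\]
Here $v(i)$ is the vertex carrying the point $i$, the factor for $v$ uses the $\kappa$
classes of $v$, and the subscript means that we take a coefficient. The edge factor is
\[
\Delta_e=\frac{\zeta'+\zeta''-\zeta''B_0(\zeta'\psi')B_1(\zeta''\psi'')
-\zeta'B_1(\zeta'\psi')B_0(\zeta''\psi'')}{\psi'+\psi''},
\]
where the primes refer to the two ends of $e$. It was conjectured by Pixton \cite{P1}
that
\begin{equation}\label{eqn:PPZ}
{\mathcal R}^m_{g,\eps}=0\qquad\text{if}\quad 3m>g-1+\sum_i\eps_i .
\end{equation}
This was proved in cohomology in \cite{PPZ}, and in the Chow ring by Janda \cite{Ja}. We
only need the contribution of the graph without edges. It gives
\begin{equation}\label{eqn:int}
{\mathcal R}^m_{g,\eps}\equiv\Big[K\prod_iB_{\eps_i}(\psi_i)\Big]_m \pmod{\partial R^*}
\qquad\text{if}\quad m+\sum_i\eps_i\equiv g-1 \pmod 2 .
\end{equation}

Pixton's full set of relations has additional parameters $p_w$, for $w>0$ and
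$w\not\equiv2 \pmod 3$. Put
\[ f=B_0(z)\Big(1+\sum_{k\ge1}p_{3k}z^k\Big)+B_1(z)\sum_{k\ge0}p_{3k+1}z^k . \]
The {\it ideal of Pixton's relations on $\Mo_{g,n}$} is the ideal of $\Q[\kappa,\psi]$
generated by the coefficients of the monomials $p_{\sigma_1}p_{\sigma_2}\cdots$ in
\begin{equation}\label{eqn:Pix}
\Big[e^{-\{\log f\}_\kappa}\prod_iB_{\eps_i}(\psi_i)\Big]_m,
\qquad 3m-g-1-|\sigma|-\sum_i\eps_i\in2{\mathbb Z}_{\ge0},
\end{equation}
where $\kappa_0=2g-2+n$. For $n=0$ these are the Faber-Zagier relations \cite{PP}.

Finally, let $\gw{g}{\vw_1\cdots\vw_k}$ be the genus-$g$ correlation functions on the big
phase space of a compact symplectic manifold, with the notation of \cite{KL}. When a
tautological relation is turned into a universal equation, a $\psi$ class acts as Liu's
operator $T(\vw)=\tau_+(\vw)-\gw{0}{\vw\,\gamma^\alpha}\gamma_\alpha$ from \cite{Li}, and
an edge becomes a contraction of indices. Polynomials in $\kappa$ classes are first
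written as push-forwards of $\psi$ monomials, and so they give additional insertions.

\section{Proof of the topological recursion relations}

\subsection{Pad\'e approximants for the two series}

The following lemma says that the Pad\'e approximants we need are nondegenerate. The
proof is a Wronskian argument of a kind which is classical in transcendence theory.

\begin{lem}\label{lem:pade}
For every $a\ge0$ there are unique polynomials $u_a,v_a\in\Q[z]$, with
$\deg u_a\le\lfloor a/2\rfloor$ and $\deg v_a\le\lfloor(a-1)/2\rfloor$, such that
\[ E_a(z):=u_a(z)B_0(z)+v_a(z)B_1(z)=z^a+O(z^{a+1}). \]
\end{lem}

\pf
The coefficients $\beta_m$ of $B_0$ satisfy
$(m+1)\beta_{m+1}=-12(6m+1)(6m+5)\beta_m$. So the coefficient of $z^{m+1}$ in $B_1-B_0$
is $144(6m+1)\beta_m$, and comparing coefficients gives
\[ 864z^2B_0'=B_1-(1+144z)B_0,\qquad 864z^2B_1'=B_0-(1-144z)B_1 . \]
Therefore $\rho=B_1/B_0$ satisfies the Riccati equation
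\begin{equation}\label{eqn:ric}
864z^2\rho'=1-\rho^2+288z\rho .
\end{equation}

We first show that \eqref{eqn:ric} has no rational solution $r$. Such a solution has no
pole at $0$, because the pole of $r^2$ could not be cancelled. Hence $r(0)=\pm1$. The
equation is preserved by $r(z)\mapsto-r(-z)$, so we may assume that
$r=1+\sum_{m\ge1}(-1)^{m-1}s_mz^m$. Then $s_1=144$, and
\[ 2s_m=\big(864(m-1)-288\big)s_{m-1}+\sum_{0<i<m}s_is_{m-i}\qquad(m\ge2). \]
Thus all $s_m$ are positive and $s_m\ge288(m-1)s_{m-1}$. The series diverges, so $r$ is
not rational.

The pairs $(u,v)$ which satisfy the degree bounds form a vector space of dimension $a+1$.
It is therefore enough to show that the map $(u,v)\mapsto uB_0+vB_1$ to
$\Q[z]/(z^{a+1})$ is injective. Suppose that $(u,v)\ne0$ and that
$e:=u+v\rho=O(z^{a+1})$. Then $v\ne0$. The polynomial
\[ Q=864z^2(uv'-u'v)+u^2-v^2+288z\,uv \]
has degree at most $a$, since $\lfloor a/2\rfloor+\lfloor(a-1)/2\rfloor=a-1$.
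Substituting $u=e-v\rho$ gives
\[ Q=v^2\big(864z^2\rho'+\rho^2-1-288z\rho\big)+O(z^{a+1})=O(z^{a+1}). \]
Hence $Q=0$. This says that $-u/v$ is a rational solution of \eqref{eqn:ric}, which is a
contradiction. $\Box$

\vspace{10pt}
We write
\[ E_a(z)=\sum_{k\ge0}\ \sum_{\eps\in\{0,1\}}c^a_{k,\eps}\,z^kB_\eps(z). \]
The degree bounds in Lemma~\ref{lem:pade} give
\begin{equation}\label{eqn:wt}
c^a_{k,\eps}\ne0\quad\Longrightarrow\quad 3k+\eps\le\lfloor3a/2\rfloor .
\end{equation}
For example,
\[ E_0=B_0,\qquad E_1=\frac{B_1-B_0}{144},\qquad E_2=\frac{(1+144z)B_0-B_1}{51840}. \]

\subsection{Proof of Theorem~\ref{thm:TRR}}

Assume that $\sum_i\lceil3a_i/2\rceil\ge g+1$, and put $d=\sum_ia_i$. Given
$k=(k_1,\ldots,k_n)$ and $\eps_1,\ldots,\eps_n$, let $|k|=\sum_ik_i$, and define
$\eps_0\in\{0,1\}$ by
\[ d-|k|+\eps_0+\eps_1+\cdots+\eps_n\equiv g-1\pmod2 . \]
The topological recursion relation is the following equation on $\M_{g,n+1}$:
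\begin{equation}\label{eqn:TRR}
\sum_{k_1,\ldots,k_n}\ \sum_{\eps_1,\ldots,\eps_n}
\Big(\prod_{i=1}^nc^{a_i}_{k_i,\eps_i}\,\psi_i^{k_i}\Big)\,
{\mathcal R}^{d-|k|}_{g,(\eps_0,\eps_1,\ldots,\eps_n)}=0 .
\end{equation}
To see that it holds, consider a term with nonzero coefficient. By \eqref{eqn:wt},
\[ 3(d-|k|)-\sum_{i=1}^n\eps_i\ \ge\ \sum_{i=1}^n\big(3a_i-\lfloor3a_i/2\rfloor\big)
=\sum_{i=1}^n\lceil3a_i/2\rceil\ >\ g-1+\eps_0 . \]
So this term vanishes by \eqref{eqn:PPZ}.

By the choice of $\eps_0$, formula \eqref{eqn:int} applies to every term of
\eqref{eqn:TRR}. For both values of $\eps_0$ we have $B_{\eps_0}(\psi_0)\equiv1$ modulo
$\psi_0$. Therefore, modulo $\partial R^*$ and polynomial multiples of $\psi_0$, the left
hand side of \eqref{eqn:TRR} equals
\[ \Big[K\prod_{i=1}^nE_{a_i}(\psi_i)\Big]_d=\psi_1^{a_1}\cdots\psi_n^{a_n}. \]
The last equality holds because $K$ has constant term 1 and the leading terms of the
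$E_{a_i}$ already have total degree $d$. This proves case (i).

For case (ii), we may assume that $P$ is a monomial which does not contain $\psi_0$. We
use induction on the number $m$ of $\kappa$ factors, for all $n$ at once. If $m=0$, then
$\sum_i\lceil3a_i/2\rceil\ge3d/2>g$, and case (i) applies. If
$P=\kappa_{b_1}\cdots\kappa_{b_m}\prod_i\psi_i^{a_i}$ with $m\ge1$, then
\eqref{eqn:forget} gives
\[ P=\pi_*(\psi_\bullet\widetilde P),\qquad
\widetilde P=\psi_\bullet^{b_m}\prod_{l<m}(\kappa_{b_l}-\psi_\bullet^{b_l})
\prod_i\psi_i^{a_i}. \]
The polynomial $\widetilde P$ has degree $d$, and its monomials have fewer than $m$
factors of type $\kappa$. By induction,
$\widetilde P-\psi_0\widetilde P'\in\partial R^*$ for some polynomial $\widetilde P'$. Now
multiply by $\psi_\bullet$ and push forward. By \eqref{eqn:forget} and \eqref{eqn:push},
\[ P-\psi_0\,\pi_*(\psi_\bullet\widetilde P')\in\partial R^*, \]
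and $\pi_*(\psi_\bullet\widetilde P')$ is a polynomial in the $\psi$ and $\kappa$ classes.
$\Box$

\vspace{10pt}
We add three comments on these relations.
\begin{enumerate}
\item For $g=3$ and $a_1=a_2=1$, equation \eqref{eqn:TRR} reads
\[ \psi_1\psi_2\equiv\tfrac16\,\psi_0\,(5\kappa_1+\psi_1+\psi_2-35\psi_0)
\pmod{\partial R^*(\M_{3,3})}. \]
On $\Mo_{3,3}$ this agrees with the description of the top tautological group in
\cite{BSZ}.
\item Suppose that $\sum_i\lceil3a_i/2\rceil>g$. For every compact symplectic manifold,
equation \eqref{eqn:TRR} gives a universal expression for
\[ \gw{g}{\vw_0\;T^{a_1}(\vw_1)\cdots T^{a_n}(\vw_n)} . \]
Each of its terms is either a genus-$g$ function containing some $T^k(\vw_0)$ with
$k\ge1$, or the contribution of a graph with at least one edge.
\item By homological stability, multiplication by $\psi_0$ is injective on
$R^*(\Mo_{g,1})$ up to degree about $g/3$. Poincar\'e duality, with socle in degree $g-1$,
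would make it surjective from degree about $2g/3$ on. Theorem~\ref{thm:TRR} proves this
surjectivity without any duality.
\end{enumerate}

\section{Vanishing and nonvanishing in the tautological ring of $\Mo_{g,n}$}

For $j\ge1$ put
\[ V_j=\prod_{1\le i<l\le j}(\psi_l-\psi_i),\qquad
g_j=\sum_{a=0}^{j-1}\lceil3a/2\rceil . \]
Thus $g_1,g_2,g_3,g_4,g_5=0,2,5,10,16$. If the columns of $\mu$ have lengths
$j_1,\ldots,j_r$, then $V_\mu$ is a product of copies of $V_{j_1},\ldots,V_{j_r}$ in
disjoint sets of variables. It has degree $d(\mu)=\sum_s\binom{j_s}{2}$, and
$g(\mu)=\sum_sg_{j_s}$.

Let ${\rm Alt}$ be the projection onto the sign character of the group
$S_{j_1}\times\cdots\times S_{j_r}$ which permutes the points within each column. Every
polynomial in the image of ${\rm Alt}$ is divisible by $V_\mu$. In particular,
${\rm Alt}$ kills every polynomial whose degree in $\psi_1,\ldots,\psi_n$ is less than
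$d(\mu)$.

\subsection{Proof of Theorem~\ref{thm:rep}(i) and (ii)}

Suppose that $g<g(\mu)$. Give each point in row $i$ the exponent $i-1$, and let $P$ be the
resulting monomial. Theorem~\ref{thm:TRR}(i) gives
$P-\psi_0P'\in\partial R^*(\M_{g,n+1})$ with $\deg P'=d(\mu)-1$. The projection
${\rm Alt}$ kills $\psi_0P'$, and sends $P$ to a nonzero multiple of $V_\mu$. So
$V_\mu\in\partial R^*(\M_{g,n+1})$. Multiplying by $\psi_0$ and forgetting the point $0$,
we obtain $(2g-2+n)V_\mu\in\partial R^*(\M_{g,n})$ from \eqref{eqn:forget} and
\eqref{eqn:push}.

It follows that $V_\mu=0$ in $R^*(\Mo_{g,n})$, so ${\rm Alt}$ is zero on this whole ring.
Since ${\rm Alt}$ is not zero on $S^\mu$, that representation does not occur. This proves
(i).

For (ii), let $\ell$ be the operation on $\Q[\kappa,\psi]$ which sets $\kappa_b=0$ for all
$b\ge1$ and then applies ${\rm Alt}$. We have $\ell(V_\mu)=V_\mu$. The degree-$d(\mu)$
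part of Pixton's ideal is spanned by products of a monomial and a generator
\eqref{eqn:Pix}. After the $\kappa$ classes are set to zero, such a product is a constant
multiple of
\[ \Big[\prod_i\psi_i^{k_i}B_{\eps_i}(\psi_i)\Big]_{d(\mu)},
\qquad\text{where}\quad 3d(\mu)\ge g+1+\sum_i(3k_i+\eps_i). \]
If ${\rm Alt}$ does not kill this polynomial, then the numbers $3k_i+\eps_i$ are distinct
within each column. Their possible values $0,1,3,4,6,\ldots$ are the numbers
$\lfloor3a/2\rfloor$ for $a\ge0$. Hence
\[ \sum_i(3k_i+\eps_i)\ \ge\ \sum_s\sum_{a<j_s}\lfloor3a/2\rfloor=3d(\mu)-g(\mu), \]
and therefore $g(\mu)\ge g+1$. So if $g\ge g(\mu)$, then $\ell$ kills Pixton's ideal in
degree $d(\mu)$, and $V_\mu$ is not in that ideal. $\Box$

\begin{rem}
With an additional point $0$, the operation $\ell$ also kills all multiples of $\psi_0$ of
degree $d(\mu)$. So for $g\ge g_j$, Pixton's relations do not make $V_j$ divisible by
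$\psi_0$. Since $g_j=\frac32\binom j2+\frac12\lfloor j/2\rfloor$, they cannot lower the
bound $2g/3$ in Theorem~\ref{thm:TRR}(ii) by more than $O(\sqrt g)$.
\end{rem}

\subsection{Two nonzero classes on surfaces with boundary}

We use three known results.

First, $\lambda_g\lambda_{g-1}$ vanishes on every boundary divisor of $\M_{g,n}$ whose
general curve has no component of genus $g$ \cite{Fa}. There is a constant $C_g\ne0$ such
that
\begin{equation}\label{eqn:Faber}
\int_{\M_{g,n}}\psi_1^{k_1}\cdots\psi_n^{k_n}\,\lambda_g\lambda_{g-1}
=C_g\,\frac{(2g-3+n)!}{\prod_i(2k_i-1)!!}
\end{equation}
whenever all $k_i\ge1$ and $\sum_ik_i=g-2+n$ (cf.\ \cite{GP}, \cite{LX}). With the
convention $(-1)!!=1$, this formula also holds when exactly one exponent, say $k_1$, is
zero. This follows from the string equation by induction on $n$, because
$\sum_{i\ge2}(2k_i-1)=2g-3+n$.

Second, by Deligne \cite{De}, the image of the restriction map
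$H^k(\M_{g,n})\to H^k(\Mo_{g,n})$ is the weight-$k$ subspace $W_kH^k(\Mo_{g,n})$. Its
kernel is spanned by push-forwards from the normalizations of the boundary divisors.

Third, $H^4(\M_{g,n})$ is spanned by tautological classes for all $g$ and $n$, by a
theorem of Canning-Larson-Payne \cite{CLP}.

\begin{lem}\label{lem:hankel}
Let $j\ge2$ and $g=(j-1)^2+1$. Then $V_j\ne0$ in $H^*(\Mo_{g,j+1})$.
\end{lem}

\pf
The class $V_j\lambda_g\lambda_{g-1}$ vanishes on every boundary divisor of $\M_{g,j}$. It
suffices to check this for a divisor with $s\ge2$ marked points on a rational component.
There $V_j$ has a factor of degree $\binom s2$ pulled back from $\M_{0,s+1}$, which has
dimension $s-2<\binom s2$.

Let $\pi:\M_{g,j+1}\to\M_{g,j}$ forget the point $0$, and put
\[ Z=\psi_0\,\pi^*(V_j\lambda_g\lambda_{g-1}). \]
A boundary divisor of $\M_{g,j+1}$ either maps into the boundary of $\M_{g,j}$, or is a
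section of $\pi$ on which $\psi_0=0$. So $Z$ vanishes on all of them. The classes $V_j$
and $\pi^*V_j$ agree on $\Mo_{g,j+1}$. By Deligne's description of the kernel, it is
enough to show that $\int Z\,\pi^*V_j\ne0$. We have
\[ \int_{\M_{g,j+1}}Z\,\pi^*V_j=(2g-2+j)\int_{\M_{g,j}}V_j^2\,\lambda_g\lambda_{g-1}. \]
The polynomial $V_j^2$ has degree $j(j-1)=g-2+j$, and each of its monomials has at most
one zero exponent. Expanding both Vandermonde determinants and using \eqref{eqn:Faber}, we
get
\[ \int_{\M_{g,j}}V_j^2\,\lambda_g\lambda_{g-1}
=C_g\,(2g-3+j)!\;j!\;\det\Big(\frac1{(2a+2b-1)!!}\Big)_{0\le a,b<j}. \]
Multiply row $a$ of this matrix by $(2a+2j-3)!!$. Column $b$ then consists of the values
at $a=0,\ldots,j-1$ of a polynomial of degree exactly $j-1-b$. Hence the determinant is
nonzero. $\Box$

\begin{pro}\label{pro:blocks}
We have $V_2\ne0$ in $H^2(\Gamma^1_{2,2})$, and $V_3\ne0$ in $H^6(\Gamma^1_{5,3})$.
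\end{pro}

\pf
The circle bundle of the cotangent line at the point $0$ over $\Mo_{g,n+1}$ is a
classifying space for $\Gamma^1_{g,n}$. By the Gysin sequence,
\begin{equation}\label{eqn:gysin}
\ker\big(H^*(\Mo_{g,n+1})\to H^*(\Gamma^1_{g,n})\big)=\psi_0\,H^*(\Mo_{g,n+1}).
\end{equation}
Let $(j,g)$ be $(2,2)$ or $(3,5)$, and put $d=\binom j2$. Suppose that $V_j=\psi_0x$ with
$x\in H^{2d-2}(\Mo_{g,j+1})$. Multiplication by $\psi_0$ is a morphism of mixed Hodge
structures of type $(1,1)$, so it is strict for the weight filtration. Since $V_j$ has
weight $2d$, we may choose $x$ in $W_{2d-2}$. Then $x$ is restricted from
$H^{2d-2}(\M_{g,j+1})$.

Here $2d-2$ is $0$ or $4$, so $x$ is a polynomial of degree $d-1$ in the $\psi$ and
$\kappa$ classes. Antisymmetrizing over the points $1,\ldots,j$ kills $\psi_0x$ and fixes
$V_j$. Thus $V_j=0$ in $H^*(\Mo_{g,j+1})$, which contradicts Lemma~\ref{lem:hankel}.
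$\Box$

\subsection{Proof of Theorem~\ref{thm:rep}(iii) and Theorem~\ref{thm:mcg}}

We use boundary connected sums, as in Miller's work on the $\kappa$ classes \cite{Mi}. If
$\sum_sh_s\le g$ and $\sum_sn_s\le n$, then embedding disjoint subsurfaces and extending
by the identity gives a homomorphism
\[ \prod_s\Gamma^1_{h_s,n_s}\longrightarrow\Gamma^1_{g,n}. \]
The $\psi$ class of a point in one of the subsurfaces pulls back to the $\psi$ class of
that factor. By the K\"unneth formula, a product of $\psi$ polynomials which are nonzero
on the respective factors is nonzero on $\Gamma^1_{g,n}$.

Let $\mu$ have at most three rows. Take $\mu_3$ factors $\Gamma^1_{5,3}$ and
$\mu_2-\mu_3$ factors $\Gamma^1_{2,2}$. Their total genus is $2\mu_2+3\mu_3=g(\mu)$. By
Proposition~\ref{pro:blocks}, $V_\mu\ne0$ in $H^*(\Gamma^1_{g,n})$ for all $g\ge g(\mu)$.
This class is pulled back from $\Mo_{g,n}$, which proves Theorem~\ref{thm:rep}(iii).

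Taking $\mu=(k,k,k)$ with $k=\lfloor g/5\rfloor$ gives $\tau(g)\ge3k$. The bound
$\tau(g)\le2g/3$ follows from Theorem~\ref{thm:TRR}(ii) and \eqref{eqn:gysin}. In the same
way, Theorem~\ref{thm:TRR}(i) shows that the monomial in Theorem~\ref{thm:mcg} vanishes if
$2m_1+3m_2>g$.

For the converse, note that $V_2$ and $V_3$ are signed sums of permutations of $\psi_1$
and of $\psi_1\psi_2^2$. So $\psi_1\ne0$ on $\Gamma^1_{2,1}$, and $\psi_1\psi_2^2\ne0$ on
$\Gamma^1_{5,2}$. The product of $m_1-m_2$ classes of the first kind and $m_2$ of the
second kind is nonzero as soon as $g\ge2(m_1-m_2)+5m_2=2m_1+3m_2$. $\Box$

\section{Applications to the size and duality of tautological rings}\label{sec:app}

\begin{pro}
For fixed $g$ there are constants $c,C>0$ such that, for all $n\ge1$,
\[ c\,n^{\lfloor g/2\rfloor}\le\dim R^*(\Mo_{g,n})\le C\,n^{\lfloor g/2\rfloor}. \]
The same holds for the image of this ring in cohomology.
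\end{pro}

\pf
Put $k=\lfloor g/2\rfloor$. For $n\ge2k$, the representation $S^{(n-k,k)}$ occurs in the
image in cohomology by Theorem~\ref{thm:rep}(iii). It has dimension
$\binom nk-\binom n{k-1}$, which gives the lower bound.

By \cite{GV}, the ring is a quotient of the space of polynomials of degree less than $g$.
This space is a sum of a bounded number of permutation modules, each of which is a
quotient of $\Q[S_n/S_{n-t}]$ for some $t<g$. By the branching rule, its number of
irreducible summands is bounded independently of $n$. By Theorem~\ref{thm:rep}(i), a
summand $S^\mu$ which survives in the ring satisfies $2(n-\mu_1)\le g(\mu)\le g$. Hence
$\dim S^\mu\le n^{n-\mu_1}\le n^k$. $\Box$

\vspace{10pt}
Let $p(m)$ be the number of partitions of $m$.

\begin{pro}
For all $d$ we have $\dim R^d(\Mo_g)\le\sum_{m\le2g/3}p(m)$. Consequently,
\[ \log\dim R^*(\Mo_g)\le\Big(\frac{2\pi}3+o(1)\Big)\sqrt g . \]
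The quotient of $\Q[\kappa_1,\kappa_2,\ldots]$ by the Faber-Zagier relations has dimension
at least $\exp((2\pi/3-o(1))\sqrt g)$.
\end{pro}

\pf
By repeated use of Theorem~\ref{thm:TRR}(ii), $R^{d+1}(\Mo_{g,1})$ is spanned by products
of a power of $\psi_0$ and a $\kappa$ monomial of degree at most $2g/3$. Push-forward maps
this space onto $R^d(\Mo_g)$, which gives the first bound. The second follows from
Looijenga's vanishing \cite{Lo} and the estimate $\log p(m)\sim\pi\sqrt{2m/3}$.

The Faber-Zagier relations span an ideal \cite{PP}. Those of degree $d$ are indexed by
certain partitions of size less than $3d-g$ with no part congruent to 2 modulo 3. Since
the allowed parts have density $2/3$, there are at most
$\exp((2\pi/3+o(1))\sqrt{3d-g})$ of them. On the other hand,
$p(d)=\exp((2\pi/3+o(1))\sqrt{3d/2})$. Take $d=\lfloor\theta g\rfloor$ with
$1/3<\theta<2/3$. Then $3\theta-1<3\theta/2$, so the quotient has dimension
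$(1-o(1))p(d)$ in degree $d$. Now let $\theta$ tend to $2/3$. $\Box$

\vspace{10pt}
Let $RH^*(\Mo_{g,n})$ be the image of the tautological ring in cohomology.
Buryak-Shadrin-Zvonkine \cite{BSZ} proved that the classes $\psi_i^{g-1}$ form a basis of
its top part $RH^{g-1}(\Mo_{g,n})$. The pairing conjecture for $\Mo_{g,n}$ asserts that a
class of degree $d$ is zero if its product with every class of degree $g-1-d$ is zero.

\begin{pro}
Let $k\ge2$. The class $V_{(k,k,k)}\in RH^{3k}(\Mo_{5k,3k})$ is nonzero, and its product
with every class in $RH^{2k-1}(\Mo_{5k,3k})$ is zero. In particular, the pairing
conjecture fails on $\Mo_{10,6}$.
\end{pro}

\pf
The class is nonzero by Theorem~\ref{thm:rep}(iii). Let $G=(S_3)^k$ permute the points
within the columns. As a representation of $G$, the top part $RH^{5k-1}$ is the
permutation representation on the $3k$ points. Each of its irreducible summands is trivial
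on $k-1$ of the factors of $G$, and is trivial or standard on the remaining factor.

Let $P$ be a monomial of degree $2k-1$, and let $e_s$ be its degree in the $\psi$ classes
of column $s$. Then $V_{(k,k,k)}P$ lies in the image of the representation
\[ \bigotimes_{s=1}^k\ V_3\cdot\Q[\psi_1,\psi_2,\psi_3]_{e_s}. \]
The $S_3$-module $V_3\cdot\Q[\psi_1,\psi_2,\psi_3]_e$ contains the trivial representation
only if $e\ge3$, and the standard representation only if $e\ge1$. So a nonzero image
requires $\sum_se_s\ge3(k-1)+1$. This is impossible, since $3k-2>2k-1$. $\Box$

\begin{rem}
Lemma~\ref{lem:hankel} also gives $V_4\ne0$ on $\Mo_{10,4}$, and $g_4=10$. For a single
column, the first case in which we cannot decide whether Theorem~\ref{thm:rep}(i) is sharp
is $V_5\in R^{10}(\Mo_{16,5})$. If $V_j$ vanished on $\Mo_{g_j,j}$ for some $j$, then
Theorem~\ref{thm:rep}(ii) would show that Pixton's relations are incomplete already for
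smooth curves.
\end{rem}

\begin{thebibliography}{CKPPPS}

\bibitem[BSZ]{BSZ} A. Buryak, S. Shadrin and D. Zvonkine,
{\it Top tautological group of $\Mo_{g,n}$}, J. Eur. Math. Soc. 18 (2016).

\bibitem[CKPPPS]{CKPPPS} S. Canning, B. Kong, R. Pandharipande, D. Petersen, A. Pixton
and J. Schmitt, {\it A new tautological relation on $\M_{2,14}$ in cohomology},
arXiv:2611.17536.

\bibitem[CLP]{CLP} S. Canning, H. Larson and S. Payne,
{\it Extensions of tautological rings and motivic structures in the cohomology of
$\M_{g,n}$}, Forum Math. Sigma 12 (2024).

\bibitem[CJWZ]{CJWZ} E. Clader, F. Janda, X. Wang and D. Zakharov,
{\it Topological recursion relations from Pixton's formula}, Michigan Math. J. 73 (2023).

\bibitem[De]{De} P. Deligne, {\it Th\'eorie de Hodge II, III},
Publ. Math. IH\'ES 40 (1971) and 44 (1974).

\bibitem[Fa]{Fa} C. Faber,
{\it A conjectural description of the tautological ring of the moduli space of curves},
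in Moduli of Curves and Abelian Varieties, Vieweg, 1999.

\bibitem[FP]{FP} C. Faber and R. Pandharipande,
{\it Relative maps and tautological classes}, J. Eur. Math. Soc. 7 (2005).

\bibitem[Ge]{Ge} E. Getzler, {\it Topological recursion relations in genus 2},
in Integrable Systems and Algebraic Geometry, World Scientific, 1998.

\bibitem[GP]{GP} E. Getzler and R. Pandharipande,
{\it Virasoro constraints and the Chern classes of the Hodge bundle},
Nuclear Phys. B 530 (1998).

\bibitem[GV]{GV} T. Graber and R. Vakil,
{\it Relative virtual localization and vanishing of tautological classes on moduli spaces
of curves}, Duke Math. J. 130 (2005).

\bibitem[Io]{Io} E. Ionel, {\it Topological recursive relations in $H^{2g}(\Mo_{g,n})$},
Invent. Math. 148 (2002).

\bibitem[Ja]{Ja} F. Janda,
{\it Relations on $\M_{g,n}$ via equivariant Gromov-Witten theory of ${\mathbb P}^1$},
Algebr. Geom. 4 (2017).

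\bibitem[JW]{JW} F. Janda and X. Wang,
{\it Structures in topological recursion relations}, arXiv:2601.20673.

\bibitem[KL]{KL} T. Kimura and X. Liu, {\it A genus-3 topological recursion relation},
Comm. Math. Phys. 262 (2006).

\bibitem[LX]{LX} K. Liu and H. Xu,
{\it A proof of the Faber intersection number conjecture},
J. Differential Geom. 83 (2009).

\bibitem[Li]{Li} X. Liu,
{\it Quantum product on the big phase space and the Virasoro conjecture},
Adv. Math. 169 (2002).

\bibitem[Lo]{Lo} E. Looijenga, {\it On the tautological ring of $\Mo_g$},
Invent. Math. 121 (1995).

\bibitem[Mi]{Mi} E. Miller, {\it The homology of the mapping class group},
J. Differential Geom. 24 (1986).

\bibitem[OA]{OA} OpenAI,
{\it A high-arity counterexample to Pixton completeness in Chow},
preprint, 2026, github.com/openai/math.

\bibitem[PP]{PP} R. Pandharipande and A. Pixton,
{\it Relations in the tautological ring of the moduli space of curves}, arXiv:1301.4561.

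\bibitem[PPZ]{PPZ} R. Pandharipande, A. Pixton and D. Zvonkine,
{\it Relations on $\M_{g,n}$ via 3-spin structures}, J. Amer. Math. Soc. 28 (2015).

\bibitem[P1]{P1} A. Pixton,
{\it Conjectural relations in the tautological ring of $\M_{g,n}$}, arXiv:1207.1918.

\bibitem[P2]{P2} A. Pixton,
{\it The tautological ring of $\Mo_{25}$ is not Gorenstein}, arXiv:2609.15949.

\end{thebibliography}

\end{document}
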